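\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\def\R{\mathbb R}\def\C{\mathbb C}\def\E{\mathbb E}\def\P{\mathbb P}
\def\F{\mathscr F}\def\d{{\rm d}}\def\e{{\rm e}}\def\vv{\varepsilon}
\def\g{\mathfrak g}\def\h{\mathfrak h}\def\f{\mathfrak f}\def\GG{\Gamma}
\def\<{\langle}\def\>{\rangle}\def\K{{\bf K}}
\def\Re{\operatorname{Re}}\def\tr{\operatorname{tr}}

\title{\bf Co-adapted Couplings for Degenerate Diffusions and Kendall's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Kendall conjectured that a $d$-dimensional Brownian motion admits a successful co-adapted coupling together with any finite set of its iterated path and time integrals. We prove the conjecture for $d=1$ and disprove it for every $d\ge2$. For a hypoelliptic equation with planar additive noise and quadratic drift, co-adapted solutions from distinct points never meet. The same happens on the free Carnot groups of step three and rank at least ten. In the positive direction, successful co-adapted couplings are constructed for all ergodic H\"ormander diffusions which have one noise or are of step two.
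\end{abstract}

\section{Introduction}

Derivative formulae of Bismut type \cite{Bi,EL} and couplings \cite{LR} are the two main probabilistic routes to the regularity of a diffusion semigroup. For elliptic diffusions, neither needs to look into the future of the noise. The situation is less clear for degenerate equations such as
\begin{equation}\label{WZ}
\begin{cases}\d X^{(1)}_t=Z^{(1)}(X^{(1)}_t,X^{(2)}_t)\d t,\\
\d X^{(2)}_t=Z^{(2)}(X^{(1)}_t,X^{(2)}_t)\d t+\d B_t.\end{cases}
\end{equation}
For linear $Z^{(1)}$, adapted couplings were found by Guillin and Wang \cite{GW}. For non-linear $Z^{(1)}$, Wang and Zhang \cite{WZ} point out the difficulty of finding them, and use an anticipating control to obtain their derivative formula. One would like to know whether anticipation is really needed: does H\"ormander's condition suffice to make two solutions meet, by a rule which uses only the past? This question goes back to Ben Arous, Cranston and Kendall \cite{BCK}, and Kendall \cite{K} stated its model case as a conjecture. Our aim is to settle this conjecture in every dimension.

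We work with the general equation
\begin{equation}\label{E}
\d X_t=A_0(X_t)\d t+\sum_{i=1}^dA_i(X_t)\circ\d B^i_t
\end{equation}
on $\R^N$, with smooth vector fields and without explosion. Throughout, a \emph{coupling} is a pair $(B,B')$ of $d$-dimensional Brownian motions with respect to one and the same filtration $(\F_t)$. Such couplings are called co-adapted, and they include all Markovian ones. If $X,X'$ solve \eqref{E} with noises $B,B'$, we put $\tau=\inf\{t:X_t=X'_t\}$, and call the coupling \emph{successful} if $\tau<\infty$ a.s.

To state the conjecture, take generators $e_1,\dots,e_d$ of weight $1$ and $e_0$ of weight $2$. Let $\g$ be their free Lie algebra modulo brackets of weight greater than $s$. Let $\h=\h_1\oplus\dots\oplus\h_s$ be the ideal generated by $e_1,\dots,e_d$, graded by weight, and let $G=\exp\g$, $H=\exp\h$. The solution in $G$ of
$$\d S_t=S_t\Big(e_0\d t+\sum_{i=1}^de_i\circ\d B^i_t\Big),\qquad S_0=1,$$
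is denoted by $S_t(B)$. It records all iterated Stratonovich integrals of $(t,B_t)$ of weight at most $s$. The difference between two copies is
\begin{equation}\label{GG}
\GG_t=S_t(B)^{-1}\GG_0S_t(B').
\end{equation}
It can reach $1$ only if $\GG_0\in H$. Kendall's conjecture is that the following holds for all $d$ and $s$.

\paragraph{$\K(d,s)$} For every $\GG_0\in H$ there is a coupling under which $\GG_t$ hits $1$ almost surely.

\medskip
The cases $\K(1,3)$ and $\K(2,2)$ are in \cite{BCK}, and $\K(d,2)$ is the main result of \cite{K}. Kendall and Price \cite{KP} coupled a real Brownian motion with its repeated time integrals. Banerjee and Kendall \cite{BK2} coupled a planar one with the integrals $\int(B^1)^i(B^2)^j\circ\d B^2$, and B\'en\'efice \cite{Be} treated $SU(2)$. Co-adapted couplings are known to be slower than the best possible ones in some examples \cite{BK1,BGM}, which has motivated anticipating constructions \cite{BGM,ABBF}. To our knowledge, no case of the conjecture was known to fail, and it was open in every dimension.

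\begin{thm}\label{T1}
\begin{enumerate}
\item[$(1)$] $\K(d,s)$ holds for all $s$ if and only if $d=1$.
\item[$(2)$] $\K(d,s)$ holds for all $d$ if and only if $s\le2$.
\end{enumerate}
\end{thm}

The ``if'' part of (2) is Kendall's theorem. The two negative assertions hold in a much stronger form. Identify $\R^2$ with $\C$, let $k=2m+1$, and consider on $\C^{k+2}$ the equation
\begin{equation}\label{EX}
\d X_0=\d B,\qquad \d X_j=X_{j-1}\d t\ \ (1\le j\le k),\qquad \d Y=X_m^2\,\d t,
\end{equation}
where subscripts label coordinates. It is of the form \eqref{WZ}, with $Z^{(2)}=0$ and quadratic $Z^{(1)}$.

\begin{thm}\label{T2}
For each of the following diffusions, $\P(\tau<\infty)=0$ for every coupling and every pair of distinct initial points:
\begin{enumerate}
\item[$(1)$] the solution of \eqref{EX}, when $m$ is large enough;
\item[$(2)$] Brownian motion on the free Carnot group of step $3$ and rank $d\ge10$, that is, $B$ with its iterated path integrals of order at most $3$.
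\end{enumerate}
\end{thm}

Both diffusions have smooth transition densities. For \eqref{EX}, repeated brackets of the noise with the drift give, for each $c\in\C$, the fields $c\partial_{X_j}$ with $j\le m$ and then $c\partial_{X_{m+1}}+2cX_m\partial_Y$. Bracketing these gives the $Y$-directions, and further brackets with the drift give the rest. By scaling and continuity of the density, the laws at time $t$ from any two initial points merge in total variation as $t\to\infty$. So the obstruction comes from adaptedness alone. It survives on compact spaces: a lattice is countable, so (2) also holds on every compact quotient of the group by a lattice.

The positive assertions extend to variable coefficients. For $v\in\g$, let $A_v$ be the vector field obtained by substituting $A_i$ for $e_i$ in the brackets of weight at most $s$. We use H\"ormander's condition in the following form.

\paragraph{(H)} $\{A_v(x_0):v\in\h\}=\R^N$ at a given point $x_0$.

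\begin{thm}\label{T3}
Assume {\bf (H)}, and let either $d=1$ with $s$ arbitrary, or $s\le2$ with $d$ arbitrary.
\begin{enumerate}
\item[$(1)$] There exist $C,\alpha>0$ and a neighbourhood $U$ of $x_0$ such that any initial points $x,x'\in U$ admit a coupling with
$$\P(\tau>t)\le C\big(|x-x'|^{1/s}t^{-1/2}\big)^\alpha,\qquad t\in(0,1].$$
\item[$(2)$] Suppose also that the law of $X_t$ converges in total variation, from every initial point, to a probability measure $\pi$ whose support contains $x_0$. Then every pair of initial points admits a successful coupling.
\end{enumerate}
\end{thm}

The role of the dimension can be seen as follows. When $B'$ is close to $B$, some components of the difference are martingales, whose coefficients we can choose but whose driving noise we cannot. A real Brownian motion hits points and a planar one does not. The main difficulty is to rule out couplings far from the synchronous one, since planar Brownian motion only just fails to hit points. The long chain in \eqref{EX} makes such couplings lose more than they gain.

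Section 2 gives a criterion for $\K(d,s)$ and shows that it passes to variable coefficients. Theorem \ref{T2} is proved in Section 3. In Section 4 we check the criterion for (I) $d=1$ and (II) $s=2$, which completes the proofs of Theorems \ref{T1} and \ref{T3}. We do not decide every individual pair $(d,s)$, and the number $10$ is not claimed to be optimal.

\section{A General Result}

For $g=\exp(\sum_jv_j)\in G$, with $v_j$ of weight $j$, put $\|g\|=\max_j|v_j|^{1/j}$. Then $\|g^{-1}\|=\|g\|$ and $\|gg'\|\le C(\|g\|+\|g'\|)$. The law of $r^{-1}\sup_{t\le r^2}\|S_t(B)\|$ does not depend on $r$ and has all moments. Hence, for any random time $T$,
\begin{equation}\label{tail}
\P\Big(\sup_{t\le T}\|S_t(B)\|>\lambda r\Big)\le\P(T>\lambda r^2)+C\lambda^{-1/2},\qquad\lambda,r>0.
\end{equation}
We consider the following condition.

\paragraph{(C)} For every $\GG_0\in H$ with $\|\GG_0\|=1$, there exist a coupling, a stopping time $T$ and $\alpha>0$ such that $\E T^\alpha<\infty$ and $\E\|\GG_T\|^\alpha<1$.

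\begin{thm}\label{T4}
For given $d$ and $s$, condition {\bf (C)} is equivalent to $\K(d,s)$. If it holds, then:
\begin{enumerate}
\item[$(1)$] there exist $C,\alpha>0$ and couplings, depending measurably on $\GG_0\in H$, for which the hitting time $\tau$ of $1$ satisfies $\E\tau^{\alpha/2}\le C\|\GG_0\|^\alpha$;
\item[$(2)$] both assertions of Theorem \ref{T3} hold for every equation satisfying {\bf (H)}.
\end{enumerate}
\end{thm}

\begin{proof}
Assume $\K(d,s)$, and let $\d B'=\d B$ after $\GG$ hits $1$. Then $\P(\GG_T\ne1)<1$ for some constant $T$. Since $\E\|\GG_T\|^\alpha\to\P(\GG_T\ne1)$ as $\alpha\downarrow0$, {\bf (C)} follows. The converse is contained in (1).

Assume {\bf (C)}. By Jensen's inequality we may decrease $\alpha$, so by \eqref{tail} we may suppose that $\sup_{t\le T}(\|S_t(B)\|+\|S_t(B')\|)^\alpha$ is integrable. By dominated convergence, $\E\|\GG_T\|^\alpha<1$ remains true if $T$ is truncated at a large constant. It also remains true if $\GG_0$ is moved slightly while $(B,B',T)$ is kept. By compactness, finitely many triples $(B,B',T)$ serve the whole unit sphere. Rescaling, we find constants $\alpha\le\frac12$, $\kappa<1$, $T_0$, and a measurable assignment of a triple to each $\GG_0$, such that
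\begin{equation}\label{step}
T\le T_0\|\GG_0\|^2,\qquad\E\|\GG_T\|^\alpha\le\kappa\|\GG_0\|^\alpha.
\end{equation}
We call this a \emph{step}. Steps will be concatenated, each with fresh randomness, and after the sum of their durations we let $\d B'=\d B$. By L\'evy's characterization the result is a coupling.

(1) Let $r_j$ be the value of $\|\GG\|$ after $j$ steps. Then $\E r_j^\alpha\le\kappa^jr_0^\alpha$, so the total duration $\sigma\le T_0\sum r_j^2$ satisfies $\E\sigma^{\alpha/2}\le Cr_0^\alpha$. By continuity, $\GG_\sigma=1$.

(2) Cut off the vector fields outside a ball around $x_0$. For $g=\exp v$, let $x\cdot g$ be the image of $x$ under the time-one flow of $A_v$. The Campbell--Hausdorff formula and the stochastic Taylor formula \cite{BA,Ca} give, uniformly in the initial point $x$ and for $\|g\|,\|g'\|,r\le1$,
\begin{equation}\label{Tay}
\begin{split}
&|(x\cdot g)\cdot g'-x\cdot(gg')|\le C(\|g\|+\|g'\|)^{s+1},\\
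&\E\sup_{t\le T_0r^2}|X_t-x\cdot S_t(B)|^2\le Cr^{2s+2}.
\end{split}
\end{equation}
Let $x,y$ be near $x_0$ and let $g\in H$ be near $1$. By {\bf (H)} and the implicit function theorem, there is $g^+\in H$, depending continuously on $(x,y,g)$, with $y=x\cdot g^+$ and $|\log g^+-\log g|\le C|y-x\cdot g|$. In particular,
\begin{equation}\label{IFT}
\|g^+\|\le\|g\|+C|y-x\cdot g|^{1/s}.
\end{equation}

Thus $x'=x\cdot\GG_0$ with $r:=\|\GG_0\|\le C|x-x'|^{1/s}$. Drive $X,X'$ by the step assigned to $\GG_0$. Outside an event of probability at most $Cr$, the two Taylor remainders in \eqref{Tay} are at most $r^{s+1/2}$, and so are $\|S_t(B)\|^{s+1}$ and $\|S_t(B')\|^{s+1}$ for $t\le T$. Then both solutions move by at most $Cr^{1/2}$. Moreover, with errors at most $Cr^{s+1/2}$,
$$X'_T\approx x\cdot(\GG_0S_T(B'))=x\cdot(S_T(B)\GG_T)\approx X_T\cdot\GG_T.$$
By \eqref{IFT}, $X'_T=X_T\cdot\GG^+$ with $\|\GG^+\|\le\|\GG_T\|+Cr^{1+1/(2s)}$. We start the next step from $\GG^+$, and so on.

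Let $r_0=r,r_1,\dots$ be the successive norms. We give up if an exceptional event occurs, or as soon as $\sum_{i\le j}r_i^{1/2}$ exceeds a small constant $c$, and we set the later norms equal to $0$. If $U$ and $c$ are small, then until we give up both solutions stay near $x_0$, where the cut-off has no effect. Also, \eqref{step} gives $\E r_{j+1}^\alpha\le\frac{1+\kappa}2\E r_j^\alpha$. Hence $\E\sum r_j^\alpha\le Cr^\alpha$. It follows that we give up with probability at most $Cr^\alpha$, and that the total duration satisfies $\E\sigma^{\alpha/2}\le Cr^\alpha$. If we never give up, then $X_\sigma=X'_\sigma$. This proves Theorem \ref{T3}(1).

For Theorem \ref{T3}(2), shrink $U$ so that $\P(\tau>1)\le\frac12$ for $x,x'\in U$. From any initial pair, two independent solutions lie in $U\times U$ at a suitable integer time with probability at least $\frac12\pi(U)^2>0$. If they do, try the local coupling for one unit of time. Repeating this procedure gives a successful coupling.
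\end{proof}

\section{Proof of Theorem \ref{T2}}

We may work on the canonical space of $(B,B')$ with its natural filtration. By the Kunita--Watanabe inequality, $\d\<B'^i,B^j\>=R_{ij}\d t$ for a predictable matrix $R$ of operator norm at most $1$. Put
$$\d w=\tfrac12(\d B'-\d B),\qquad\d a=\tfrac12(\d B'+\d B).$$
The covariance rates of $w$, of $a$, and of $w$ with $a$ are
\begin{equation}\label{cov}
\Sigma_w=\tfrac14(2I-R-R^*),\qquad\Sigma_a=I-\Sigma_w,\qquad\Omega=\tfrac14(R-R^*).
\end{equation}

\subsection{The planar example}

For two solutions of \eqref{EX}, let $u_j=\frac12(X_j'-X_j)$ and $a_j=\frac12(X'_j+X_j)$. Write $w=u_0$, $a=a_0$, $u=(u_1,\dots,u_k)$, and
\begin{equation}\label{zeta}
\zeta=(-1)^m\Big\{\sum_{i=0}^m(-1)^ia_{m-i}u_{m+1+i}-\tfrac14(Y'-Y)\Big\}.
\end{equation}
The differential of the sum telescopes to $a_mu_m\d t+(-1)^mu_k\d a$, while $\d(Y'-Y)=4a_mu_m\d t$. Therefore
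\begin{equation}\label{red}
\d u_j=u_{j-1}\d t\quad(1\le j\le k),\qquad\d\zeta=u_k\,\d a.
\end{equation}
The solutions coincide exactly when $(w,u,\zeta)=0$.

We measure $u$ by the cost of steering it to zero. For $u\in\C^k$ and a bounded control $v:[0,\infty)\to\C$, let $f_{u,v}$ solve $f^{(k)}=v$ with $f^{(j)}(0)=u_{k-j}$ for $0\le j<k$. With $n=2k+2$, define
$$V(u)=\inf_v\max\Big\{\int_0^\infty|f_{u,v}|^2\d t,\ \big(20\|v\|_\infty^2\big)^n\Big\},$$
and put
$$M=\max\{V(u),|\zeta|^2\},\qquad\rho=M^{1/n},\qquad D=\max\{\rho,20|w|^2\}.$$
Brownian scaling multiplies $w,u_j,\zeta$ by $r,r^{2j+1},r^n$ respectively, and so multiplies $\rho$ and $D$ by $r^2$.

\begin{lem}\label{L1}
\begin{enumerate}
\item[$(1)$] $V$ is locally Lipschitz and vanishes only at $0$.
\item[$(2)$] $|u_k|^2\le5nV^{1-1/n}$. In particular, $|u_k|^2\le5nM/\rho$ when $M>0$.
\item[$(3)$] Along \eqref{red}, $\frac{\d}{\d t}V\ge-|u_k|^2$ at almost every time at which $20|w|^2<V^{1/n}$.
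\end{enumerate}
\end{lem}

\begin{proof}
(1) Multiplying the polynomial $f_{u,0}$ by a cut-off function, we find $v$ with $\|v\|_\infty+\|f_{u,v}\|_2\le C_k|u|$. Since $f_{u,v}$ is linear in $(u,v)$, it follows that $V(u')\le V(u)+C|u'-u|$ on bounded sets. If $V(u)=0$, then $f_{u,0}$ vanishes in $L^2(0,1)$, so $u=0$.

(2) For $\sigma>V^{1/n}$, choose $v$ with $\|f_{u,v}\|_2\le\sigma^{k+1}$ and $|v|\le\sigma^{1/2}$. On $[0,\ell]$ we have $|f_{u,v}-f_{u,0}|\le\sigma^{1/2}\ell^k/k!$. Expansion in Legendre polynomials gives $|p(0)|\le k\ell^{-1/2}\|p\|_{L^2(0,\ell)}$ when $\deg p<k$. Taking $p=f_{u,0}$ and $\ell=k\sigma/6$, we obtain
$$|u_k|\le k\ell^{-1/2}\sigma^{k+1}+k\sigma^{1/2}\frac{\ell^k}{k!}\le\big(\sqrt{6k}+k2^{-k}\big)\sigma^{k+1/2}\le3\sqrt k\,\sigma^{k+1/2}.$$

(3) From time $t$, use the control $w$ until time $t'>t$, and a nearly optimal control afterwards. This gives
$$V(u(t))\le\max\Big\{V(u(t'))+\int_t^{t'}|u_k|^2,\ \Big(20\sup_{[t,t']}|w|^2\Big)^n\Big\}.$$
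For $t'$ near $t$, the second entry is smaller than the left-hand side. So the first entry is an upper bound, and we let $t'\downarrow t$.
\end{proof}

Thus $D$ is continuous and $\tau$ is its first zero. Next we regularize $\log|\zeta|^2$. For $M>0$, let
$$F(\zeta,V)=\begin{cases}\log|\zeta|^2,&|\zeta|^2\ge V,\\
\log V+2p-\frac12p^2-\frac32,&p:=|\zeta|^2/V\le1.\end{cases}$$
This function is of class $C^2$. For $p\le1$, we have $\partial_VF=(1-p)^2/V$ and $|\nabla F|^2=4p(2-p)^2/V$, and the Hessian $\nabla^2F$ has eigenvalues $(4-2p)/V$ and $(4-6p)/V$. Here $\nabla$ acts on $\zeta$. Hence, everywhere,
\begin{equation}\label{F}
\begin{split}
&-\tfrac32\le F-\log M\le0,\qquad0\le\partial_VF\le1/M,\qquad\tfrac12\Delta F\ge4\partial_VF,\\
&|\nabla F|^2\le5/M,\qquad\nabla^2F\ge-(2/M)I.
\end{split}
\end{equation}

\begin{lem}\label{L2}
Let $g=F(\zeta,V(u))/n$ and $\Phi=g+10|w|^2\e^{-g}$. In the region $20|w|^2<\rho$, we have $|\Phi-\log D|\le1$, and the drift of $\Phi$ is non-negative under every coupling.
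\end{lem}

\begin{proof}
In this region $D=\rho$ and $\e^{-g}\ge1/\rho$. Also $\theta:=10|w|^2\e^{-g}\le\frac12\e^{3/(2n)}\le1$, which gives the first assertion.

The martingale part of $\d g$ is $b\cdot\d a$, where $|b|=|u_k||\nabla F|/n$. By Lemma \ref{L1}(2) and \eqref{F}, the number $\beta=|w||b|$ satisfies $\beta^2\le25/(20n)\le1$. If $\partial_VF\ne0$, then $M=V$ and Lemma \ref{L1}(3) applies. So the drift of $g$ is at least
$$I_1=\frac1n\Big\{-|u_k|^2\partial_VF+\frac12\tr\big(\nabla^2F\,u_k\Sigma_au_k^*\big)\Big\},$$
where $u_k$ is regarded as the real matrix of multiplication by $u_k$. By It\^o's formula, the drift of $\Phi$ is at least
\begin{equation}\label{dr}
(1-\theta)I_1+10\e^{-g}I_2,\qquad I_2=\tr\Sigma_w+\tfrac12|w|^2\,b\cdot\Sigma_ab-2w\cdot\Omega b.
\end{equation}
This expression is affine in $R$. Every contraction is a convex combination of orthogonal matrices, so it suffices to check reflections and rotations.

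If $R$ is a reflection, then $\Sigma_w$ and $\Sigma_a$ are projections of rank one and $\Omega=0$. Hence $I_1\ge-2|u_k|^2/(nM)\ge-10/\rho$ and $I_2\ge1$, so \eqref{dr} is non-negative.

If $R$ is the rotation by $2\varphi$, then $\Sigma_w=(\sin^2\varphi)I$, $\Sigma_a=(\cos^2\varphi)I$, and $\Omega$ has norm $|\sin\varphi\cos\varphi|$. Hence
$$I_1\ge\frac{|u_k|^2}n(4\cos^2\varphi-1)\partial_VF,\qquad I_2\ge\tfrac12\big(2|\sin\varphi|-\beta|\cos\varphi|\big)^2.$$
If $\cos^2\varphi\ge\frac14$, both are non-negative. Otherwise $I_1\ge-5/\rho$ and $I_2\ge\frac12(\sqrt3-\frac12)^2\ge\frac12$, so \eqref{dr} is again non-negative.
\end{proof}

The length of the chain is used in the remaining region. The next lemma says that, for large $k$, the state $u$ almost determines the only way to keep $V^{1/n}$ bounded. In Lemmas \ref{L3} and \ref{L4}, all constants are independent of $k$.

Let $\Lambda=5000$ and $\vv\in(0,1)$. Call $v:[0,2\vv]\to\C$ \emph{admissible} for $u$ if $20|v|^2\le\Lambda$ and the chain in \eqref{red}, started from $u$ and driven by $u_0=v$, stays in $\{V\le\Lambda^n\}$ on $[0,2\vv]$.

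\begin{lem}\label{L3}
For $\phi\in C_c^\infty((\vv,2\vv))$ there is a constant $C_\phi$ such that, for all $k$ and $u$ and all $v,v'$ admissible for $u$,
$$\Big|\int\phi\,(v-v')\d t\Big|\le\frac{C_\phi}k.$$
\end{lem}

\begin{proof}
Extend $v,v'$ to $[0,\infty)$ by controls of cost at most $2\Lambda^n$. Put $h=v-v'$ and $f=f_{u,v}-f_{u,v'}$. Then $|h|\le C$. Using Lemma \ref{L1}(2) on $[0,2\vv]$, we also have $\|f\|_2\le C_0^k$ with an absolute constant $C_0$.

Since $f^{(k)}=h$ with zero initial data, the Laplace transforms satisfy $\hat h(\lambda)=\lambda^k\hat f(\lambda)$ for $\Re\lambda>0$. Let $r=1/(2\e C_0)$. Then $|\hat h|\le C$ on the half-plane $\Re\lambda\ge r$, and $|\hat h|\le C\e^{-k}$ on the segment $\{r+iy:|y|\le r\}$ of its boundary. The harmonic measure of this segment, seen from $r+1+iy$, is at least $c/(1+y^2)$. The two-constants theorem gives
$$|\hat h(r+1+iy)|\le C\exp\Big[-\frac{ck}{1+y^2}\Big]\le\frac{C(1+y^2)}k,\qquad y\in\R.$$
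Now apply Parseval's identity to $\e^{-(r+1)t}h(t)$ and $\e^{(r+1)t}\phi(t)$. The Fourier transform of the latter decreases rapidly, and the assertion follows.
\end{proof}

A continuous martingale with a bounded rate of quadratic variation cannot move in such a predictable way. This leads to the following estimate.

\begin{lem}\label{L4}
For all large $k$ the following holds. Suppose $D=20|w|^2>0$ at time $0$, and let
$$T=\inf\big\{t:\ \Re(w(t)/w(0))=\tfrac12\ \text{ or }\ D(t)=250D(0)\big\}.$$
Then, under every coupling, $T$ is bounded, $D\ge D(0)/4$ on $[0,T]$, and
$$\E\log D(T)\ge\log D(0)+2.$$
\end{lem}

\begin{proof}
By scaling, let $|w(0)|=1$, so that $D\le\Lambda$ on $[0,T]$. The martingale $\mu_t=\Re(w(t\wedge T)/w(0))$ takes values in $[\frac12,16]$ and satisfies $\d\<\mu\>\le\d t$. The lower bound on $D$ is clear. Since $\frac12\log(250/4)>2$, the last assertion will follow from $\P(\mu_T=\frac12)\le\frac12$. For this it suffices to prove
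\begin{equation}\label{goal}
\E(\mu_T-1)^2\le\tfrac18.
\end{equation}

On $[0,T]$, the function $f=\Re(u_k/w(0))$ satisfies $f^{(k)}\ge\frac12$, and $|f|\le C^k$ by Lemma \ref{L1}(2). For $t\le T$, its $k$-th difference with step $t/k$ gives $\frac12(t/k)^k\le(2C)^k$. Hence $T\le C_1k$.

Fix $\vv$ and $\phi$ as in Lemma \ref{L3}, with $\phi\ge0$ and $\int\phi=1$. For $t_i=i\vv$, put
$$\eta_i=\int\phi(t)(\mu_{t_i+t}-\mu_{t_i})\d t,\qquad E_i=\{t_i<T\le t_{i+2}\}.$$
Since $\E(\eta_i|\F_{t_{i+1}})=\mu_{t_{i+1}}-\mu_{t_i}$, we have $\E(\mu_T-1)^2\le\sum_i\E\eta_i^2$.

On $\{T\le t_i\}$ we have $\eta_i=0$. On $\{T>t_i\}$, condition on $\F_{t_i}$, and write $\E_i,\P_i$ for the conditional law. Then $\E_i\eta_i=0$ and $\E_i\eta_i^2\le2\vv$. Outside $E_i$, the path $w(t_i+\cdot)$ is admissible for $u(t_i)$, so $\eta_i$ lies in a fixed set of diameter at most $C_\phi/k$. With a conditionally independent copy $\eta_i'$, symmetry gives
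\begin{align*}
\E_i\eta_i^2=\tfrac12\E_i(\eta_i-\eta_i')^2&\le C_\phi^2k^{-2}+\E_i\big[(\eta_i-\eta_i')^21_{E_i}\big]\\
&\le C_\phi^2k^{-2}+\E_i[\eta_i^21_{E_i}]+2\vv\P_i(E_i).
\end{align*}
Now $\sum_i\P(E_i)\le2$. By the Burkholder--Davis--Gundy inequality,
$$\sum_i\E\eta_i^4\le C\sum_i\E\big(\<\mu\>_{t_{i+2}}-\<\mu\>_{t_i}\big)^2\le C\vv\,\E\<\mu\>_T\le C\vv.$$
So $\sum_i\E[\eta_i^21_{E_i}]\le C\sqrt\vv$ by the Cauchy--Schwarz inequality. Summing over $t_i\le C_1k$, we get
$$\E(\mu_T-1)^2\le(1+C_1k/\vv)C_\phi^2k^{-2}+C\sqrt\vv+4\vv,$$
with $C$ absolute. Choosing first $\vv$ small and then $k$ large proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(1)]
Take $k$ as in Lemma \ref{L4}. On $\{D>0\}$, define $\Psi=\Phi$ in the region $\mathcal G=\{20|w|^2<\rho\}$, and $\Psi=\log D+1$ outside it. Then $|\Psi-\log D|\le1$, and $\Phi\le\Psi$ on the boundary of $\mathcal G$.

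Fix $t_0>0$ and $0<\delta<D(0)<K$, with $\delta<\e^{-1}$ and $K>1$. Define stopping times $0=\sigma_0\le\sigma_1\le\cdots$ as follows.
\begin{itemize}
\item If $\sigma_j\ge t_0$ or $D(\sigma_j)\notin(\delta,K)$, the sequence stays constant.
\item Otherwise, if the state at $\sigma_j$ lies in $\mathcal G$, wait until it leaves $\mathcal G$, or $D$ leaves $(\delta,K)$, or the time reaches $t_0$.
\item In the remaining case, wait for the time $T$ of Lemma \ref{L4}, restarted at $\sigma_j$.
\end{itemize}
Throughout this procedure, $\delta/4\le D\le250K$. By Lemmas \ref{L2} and \ref{L4}, applied conditionally on $\F_{\sigma_j}$, the sequence $\Psi(\sigma_j)$ is a bounded submartingale.

Of two consecutive waiting periods, at least one is of the last kind. Each of those changes $w$ by at least $\frac12\sqrt{\delta/20}$, or $D$ by at least $\delta$. By continuity of paths, $\sigma_j$ is eventually equal to some $\sigma$. Therefore
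$$\Psi(0)\le\E\Psi(\sigma)\le(1+\log\delta)\,\P(D(\sigma)\le\delta)+1+\log(250K),$$
and so $\P(D(\sigma)\le\delta)\to0$ as $\delta\downarrow0$. On the event $\{\tau<t_0,\ \sup_{t\le\tau}D(t)<K\}$ we have $\sigma<\tau$, which forces $D(\sigma)\le\delta$. This event is therefore null. Let $t_0,K\to\infty$.
\end{proof}

\begin{rem}
For the particular constructions in \cite{GW,WZ}, the obstruction is simpler and holds for every $m\ge0$. Suppose $B'=B+h$, where $h$ is adapted and $\int_0^T|\dot h|^2\d t<\infty$ a.s. After localization, $a$ is a Brownian motion under an equivalent measure. By \eqref{red}, $\zeta$ is then a time-changed planar Brownian motion, so the solutions cannot meet if $\zeta(0)\ne0$. Similarly, linearizing \eqref{zeta} gives a process with $\d\zeta=u_k\d B$. Hence, if $v\ne0$ is a $Y$-direction, the control problem of \cite[Theorem 2.1]{WZ} for the derivative along $v$ has no adapted solution.
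\end{rem}

\subsection{The free Carnot group of step three}

\begin{proof}[Proof of Theorem \ref{T2}(2)]
Let $\f_1\oplus\f_2\oplus\f_3$ be the Lie algebra, with $\f_1=\R^d$. Write $\log(X_t^{-1}X_t')=2(w+y+z)$ according to this grading. By the Campbell--Hausdorff formula,
$$\d y=[w,\circ\,\d a],\qquad\d z=[y,\circ\,\d a]+\tfrac13[w,[w,\circ\,\d w]].$$
We take $z$ in the quotient $\mathfrak q$ of $\f_3$ by the subspace $\{\sum_i[[v,e_i],e_i]:v\in\f_1\}$. Since $\Sigma_a=I-\Sigma_w$, the It\^o form of these equations is then
\begin{equation}\label{ito}
\begin{split}
\d y&=[w,\d a]+b_2\d t,\qquad b_2=\tfrac12\textstyle\sum_{i,j}\Omega_{ij}[e_i,e_j],\\
\d z&=[y,\d a]+\tfrac13[w,[w,\d w]]+b_3\d t,\qquad b_3=-\tfrac23\textstyle\sum_j[[w,\Sigma_we_j],e_j].
\end{split}
\end{equation}

Give $\f_2$ the quotient Euclidean norm from $\f_1\otimes\f_1$. Give $\mathfrak q$ the quotient norm from $\f_2\otimes\f_1$, divided by $\sqrt2$. For $v\in\f_1$ and $y_j\in\f_2$, we then have
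\begin{equation}\label{nor}
\begin{split}
&|[w,v]|^2\le\tfrac12|w|^2|v|^2,\qquad\textstyle|\sum_j[y_j,e_j]|^2\le\frac12\sum_j|y_j|^2,\\
&\textstyle\sum_i|[w,e_i]|^2=\frac{d-1}2|w|^2,\qquad\sum_i|[y,e_i]|^2\ge\frac d3|y|^2.
\end{split}
\end{equation}
For the last bound, note that the left-hand side is an $O(d)$-invariant quadratic form on the irreducible module $\f_2$. Its trace is $\frac12\dim\mathfrak q\ge d(d^2-4)/6$, while $\dim\f_2=d(d-1)/2$.

For $p=(w,y,z)\ne0$, define the smooth function $\lambda(p)$ by
\begin{equation}\label{lam}
\e^{-\lambda}|w|^2+\e^{-2\lambda}|y|^2+\e^{-3\lambda}|z|^2=1.
\end{equation}
We claim that its drift $\gamma$ is non-negative. By homogeneity, it suffices to check this where $\lambda=0$, that is, where $|p|=1$. Let $\Sigma$ be the covariance rate of $p$, and put $\tilde p=(w,2y,3z)$, $\nu=\tilde p/|\tilde p|$ and $q=\tr\Sigma_w$. It\^o's formula applied to \eqref{lam} gives
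\begin{equation}\label{key}
\begin{split}
(p\cdot\tilde p)\gamma&=\tr\Sigma+2(y\cdot b_2+z\cdot b_3)+\tfrac12|\tilde p|^2\,\nabla\lambda\cdot\Sigma\nabla\lambda-2\tilde p\cdot\Sigma\nabla\lambda\\
&\ge\tr\Sigma+2(y\cdot b_2+z\cdot b_3)-2\nu\cdot\Sigma\nu,
\end{split}
\end{equation}
where we have completed the square. We estimate the three terms.

First, apply $|\xi+\eta|^2\ge\frac34|\xi|^2-3|\eta|^2$ to the two martingale terms of $\d z$. With \eqref{nor}, this yields
\begin{align*}
\tr\Sigma&\ge q+\frac{d-1-q}2|w|^2+\frac34\Big(\frac d3-\frac q2\Big)|y|^2-\frac q{12}|w|^4\\
&\ge\frac{5q}{12}+\frac{d-1}2|w|^2+\frac d4|y|^2.
\end{align*}

Second, $\Sigma_a,\Sigma_w\le I$ imply $\Omega\Omega^*\le\Sigma_w$ and $\Sigma_w^2\le\Sigma_w$. So $|b_2|\le\frac12\sqrt q$ and $|b_3|\le\frac13|w|\sqrt q$, and
$$2|y\cdot b_2+z\cdot b_3|\le\sqrt q\,\big(|y|+\tfrac23|w|\big)\le\frac{5q}{12}+|w|^2+|y|^2.$$

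Third, the martingale part of $\nu\cdot\d p$ has the form $\xi\cdot\d w+\eta\cdot\d a$, with $|\eta|^2\le\frac12(|w|^2+|y|^2)$. Here $\xi$ is the sum of $w/|\tilde p|$ and a vector orthogonal to $w$ of length at most $|w|^2/6$, so $|\xi|^2\le\frac54|w|^2$. This martingale part equals $\frac12(\eta+\xi)\cdot\d B'+\frac12(\eta-\xi)\cdot\d B$. Hence
$$2\nu\cdot\Sigma\nu\le2(|\xi|^2+|\eta|^2)\le\tfrac72|w|^2+|y|^2.$$

Substituting into \eqref{key}, we find
$$(p\cdot\tilde p)\gamma\ge\frac{d-10}2|w|^2+\frac{d-8}4|y|^2\ge0.$$
Thus $\lambda(p_t)$ is a continuous local submartingale as long as $p_t\ne0$, and it cannot tend to $-\infty$. Consequently, if $p_t\ne0$ at some rational time, then $p$ never vanishes afterwards.

On $\{\tau<\infty\}$ we therefore have $p=0$ on all of $[0,\tau]$, almost surely. Then $X_0^{-1}X_0'$ is central and $\d B'=\d B$ on $[0,\tau]$. Hence $X_\tau^{-1}X'_\tau=X_0^{-1}X'_0\ne1$, a contradiction.
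\end{proof}

\section{Two Specific Cases}

Reflection coupling gives $\K(d,1)$. We verify {\bf (C)} by induction on $s$. As in \cite{BCK,KP,BK2}, the idea is to create a small difference in a lower component and let it act on the top component for a long time.

For random variables depending on a parameter $L\ge1$, write $\xi=O_*(r)$, where $r=r(L)$, if $\sup_L\E|\xi/r|^\gamma<\infty$ for some $\gamma>0$. This notation obeys the usual rules for sums, products and positive powers. By \eqref{tail}, $T=O_*(r^2)$ implies $\|S_T(B)\|=O_*(r)$.

\begin{lem}\label{L5}
Let $j<s$ and assume $\K(d,j)$. Suppose that, at a stopping time, $\GG=\exp(z)\tilde\GG$ with $z\in\h_s$. Let $p\in\h_j$ be known at that time, and suppose $\|\tilde\GG\|+|p|^{1/j}=O_*(r)$. Then, in time $O_*(r^2)$, we can steer $\log\GG$ to $p$ modulo weights greater than $j$, and at the end $\|\exp(-z)\GG\|=O_*(r)$.
\end{lem}

\begin{proof}
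Modulo weights greater than $j$, the element $p$ is central, so $\exp(-p)\GG_t$ evolves by \eqref{GG}. Apply Theorem \ref{T4}(1) to it. The last assertion follows from \eqref{GG}, since $z$ is central in $\g$.
\end{proof}

In both cases below we first use the lemma with $j=s-1$ and $p=0$. After this, $\log\GG=z\in\h_s$ with $z=O_*(1)$.

\subsection{Case (I): $d=1$}

\begin{thm}\label{T5}
$\K(1,s)$ holds for every $s$.
\end{thm}

\begin{proof}
Since $\h_2=0$, we may take $s\ge3$ and assume $\K(1,j)$ for $j<s$. We have $\h_s=[\h_{s-2},e_0]+[\h_{s-1},e_1]$. So we can write $z=-[p,e_0]-[p',e_1]$, with $p\in\h_{s-2}$ and $p'\in\h_{s-1}$ linear in $z$. Errors in $\log\GG$ are measured below in the Euclidean norm.

Apply Lemma \ref{L5} with $j=s-2$, target $L^{-2}p$ and $r=L^{-2/(s-2)}$. Then $\log\GG=z+L^{-2}p+O_*(L^{-2})$, and the error lies in $\h_{s-1}\oplus\h_s$.

Next, let $\d B'=\d B$ for time $L^2$, and let $Lb$ be the increment of $B$. This conjugates $\GG$ by an element whose logarithm is $Lbe_1+L^2e_0$ modulo weights greater than $2$. Therefore
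$$\log\GG=z+[p,e_0]+\tfrac12b^2[[p,e_1],e_1]+O_*(L^{-1})=-[p'',e_1]+O_*(L^{-1}),$$
where $p''=p'-\frac12b^2[p,e_1]\in\h_{s-1}$ is $O_*(1)$.

Apply Lemma \ref{L5} with $j=s-1$, target $L^{-1}p''$ and $r=L^{-1/(s-1)}$, taking the whole top component as the central factor. Then
$$\log\GG=L^{-1}p''-[p'',e_1]+O_*(L^{-1}),$$
and the error lies in $\h_s$.

Finally, let $\d B'=\d B$ until $B$ has increased by $L$. This takes time $O_*(L^2)$ and adds exactly $[p'',e_1]$ to $\log\GG$. At the final time $T$ we thus have $\|\GG_T\|=O_*(L^{-1/s})$ and $T=O_*(L^2)$. For small $\alpha$ and large $L$, this is {\bf (C)}.
\end{proof}

\paragraph{Example 4.1.} Consider a chain of oscillators with Hamiltonian
$$\sum_{i=1}^l\frac{p_i^2+q_i^2}2+\sum_{i=1}^{l-1}\frac{(q_{i+1}-q_i)^4}4,$$
and add the term $-p_1\d t+\d B_t$ to the equation for $p_1$ only. This is \eqref{WZ} with $d=1$ and a cubic $Z^{(1)}$. By \cite{CEHR}, it satisfies H\"ormander's condition everywhere and converges in total variation to its invariant measure. By Theorems \ref{T4} and \ref{T5}, it has a successful co-adapted coupling from any two initial states, for every length $l$.

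\subsection{Case (II): $s=2$}

The following result is due to Kendall \cite{K}. We include a short proof, which uses his rotation couplings together with {\bf (C)}.

\begin{thm}\label{T6}
$\K(d,2)$ holds for every $d$.
\end{thm}

\begin{proof}
The two components of $\log\GG$ satisfy
$$\d v_1=\d B'-\d B,\qquad\d v_2=\tfrac12[v_1,\circ(\d B+\d B')].$$
Choose an antisymmetric matrix $J$, linear in $z$, with $\frac12\sum_i[Je_i,e_i]=-z$. Fix an integer $l$ and repeat the following $l$ times: let $\d B'=\exp(J/(lL^2))\d B$ for time $L^2$, and then steer $v_1=O_*(L^{-1})$ back to $0$ by Lemma \ref{L5}.

By scaling, each round adds to $v_2$ the quantity
$$\frac1l\int_0^1[JW,\circ\,\d W]+O_*(L^{-2})=-\frac zl+\frac1l\int_0^1[JW,\d W]+O_*(L^{-2}),$$
where $W$ is a new Brownian motion. At the end, $\log\GG=\xi_l+O_*(L^{-2})$, where the law of $\xi_l$ does not depend on $L$ and $\E(|\xi_l|^2\,|\,z)\le C|z|^2/l$. Choose $l$ so that $\E|\xi_l|^\gamma<1$ for some $\gamma>0$. By Jensen's inequality the same holds for all smaller $\gamma$. Taking $L$ large gives {\bf (C)}.
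\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T3}]
Theorems \ref{T5} and \ref{T6} give the positive parts of Theorem \ref{T1}. Together with Theorem \ref{T4}(2), they give Theorem \ref{T3}.

Let $d\ge2$. Regard \eqref{EX} as an equation of the form \eqref{E} with $A_3=\dots=A_d=0$. It satisfies {\bf (H)} for some $s$. By Theorem \ref{T4}(2), $\K(d,s)$ would allow solutions from nearby points to meet with positive probability, contrary to Theorem \ref{T2}(1). In the same way, Theorem \ref{T2}(2) shows that $\K(d,s)$ fails for all $d\ge10$ and $s\ge3$.
\end{proof}

\end{document}
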